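\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gL}{\Lambda}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\sa}{\mathsf a}
\newcommand{\tf}{\mathsf f}
\newcommand{\wid}{\mathrm{wd}}

\title[Layering and rigidity of the Potts interface]{Interfacial layering and absence of roughening for the three-dimensional Potts model with many colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interface between two ordered phases of the nearest-neighbor $q$-state Potts model on $\Z^3$. For every sufficiently large $q$ we prove the following.
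$(A)$ The Dobrushin interface is rigid at every inverse temperature $\beta>\beta_c$, so the model has no roughening transition.
$(B)$ There is an infinite sequence $\beta_k\downarrow\beta_c$ such that the surface tension has a corner at each $\beta_k$ and is infinitely differentiable at every other $\beta>\beta_c$. Between two consecutive $\beta_k$, the ordered phases are separated by a disordered film of fixed integer thickness. At each $\beta_k$ two thicknesses coexist.
$(C)$ As $\beta\downarrow\beta_c$, the thickness is of order $|\log(\beta-\beta_c)|/\log q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At low temperature, a horizontal interface between the two phases of the three-dimensional Ising model is rigid: it stays close to a plane, however large the system \cite{Do}. It is expected to lose this property at a \emph{roughening transition}, strictly inside the ordered regime. Gielis and Grimmett \cite{GG} extended rigidity to Potts and random-cluster models at large $\beta$. They singled out as a major open question whether it holds for all $\beta>\beta_c$, and noted that the answer should depend on $q$ and on the dimension. Later work on the three-dimensional Potts interface \cite{CL,CGL} also takes $\beta$ large. A recent preprint \cite{JL} excludes roughening for the Ising model in dimension four and above. In dimension three, simulations do find a roughening transition for $q=2,3,4,6$ \cite{BBB}.

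When $q$ is large, the $q$ ordered phases coexist at $\beta_c$ with a disordered one \cite{KS,LMMRS}, and at that temperature the order--disorder interface is rigid \cite{MMRS,CK}. The interface between two \emph{ordered} phases is harder to describe, because the disordered phase wets it. This was argued by means of expansions in \cite{BL}. It was confirmed for surface tensions at $\beta_c$ in \cite{DMMR,Sc,MMRS}: the order--order tension is twice the order--disorder one. In the plane, the geometry of the wetting film at $\beta_c$ has recently been determined \cite{DGO}. In dimension three, the analogy with multilayer adsorption \cite{PSW} suggests that the film grows by discrete jumps as $\beta\downarrow\beta_c$. To our knowledge, two questions have remained open.
\begin{itemize}
\item[(A)] Is the order--order interface rigid for all $\beta>\beta_c$? Close to $\beta_c$, more and more film thicknesses have almost the same cost. There is then no dominant flat configuration around which to expand.
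\item[(B)] Does the film grow through infinitely many first order \emph{layering transitions} at a fixed value of $q$, and how fast does it grow?
\end{itemize}
We answer both questions for large $q$.

Our starting point is Lacoin's proof of layering for the Solid-On-Solid model above an attractive wall \cite{La}, which builds on \cite{DM,CM,ADM}. We take three ideas from it. Truncated contour weights, which go back to \cite{Za}, compare infinitely many flat states at once. The FKG inequality makes contour weights monotone in the parameter, so that stability has to be checked at one point only. Finally, the derivative of the free energy is confined to disjoint windows, one for each flat state, and this forces corners. Two difficulties are specific to our setting. The film consists of an unstable bulk phase, whose own expansion does not converge. Moreover there is no wall, and we must show that two fluctuating sheets repel each other strictly at every distance.

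The other works closest to ours are the general theories of low temperature interfaces in \cite{HKZ,HZ}, whose reduction to a planar contour model we follow, and the study of an Ising film on a wall in a magnetic field in \cite{Ba}.

\section{Model and results}

\subsection{The Potts interface}

For $L,H\ge1$ let $\gL=\llbracket -L,L\rrbracket^2$ and $B=\gL\times\llbracket 1-H,H\rrbracket$. Let $\partial B$ be the set of sites of $B$ with a neighbor outside $B$. For an integer $n$ with $0\le n<H-2$, set
\[
T_1=\{z\in\partial B: z_3>n\},\qquad T_2=\{z\in\partial B: z_3\le0\}.
\]
Consider the colorings $\sigma\in\{1,\dots,q\}^B$ which equal $1$ on $T_1$ and $2$ on $T_2$, with weights
\begin{equation}
\exp\Big(\beta\sum_{\{z,z'\}\subset B,\ z\sim z'}\ind\{\sigma_z=\sigma_{z'}\}\Big).
\end{equation}
We write $\cZ^n_{L,H}$ for the partition function. The case $n=0$ is the \emph{Dobrushin boundary condition}. Let $\cZ^{\rm ord}_{L,H}$ be the partition function with color $1$ on all of $\partial B$. The \emph{surface tension} is
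\begin{equation}\label{tau}
\tau(\beta)=-\lim_{L\to\infty}\frac1{|\gL|}\lim_{H\to\infty}\log\frac{\cZ^0_{L,H}}{\cZ^{\rm ord}_{L,H}}.
\end{equation}
In our range of parameters, the existence of these limits comes out of the proof.

Given $\sigma$, open each edge whose endpoints have the same color, independently, with probability $1-e^{-\beta}$. Let $\bP^n_{L,H}$ be the joint law of colors and edges. Let $\cC_i$ be the set of sites joined to $T_i$ by open paths, so that $\sigma=i$ on $\cC_i$. The transition point $\beta_c=\beta_c(q)$ is the percolation threshold of the open edges in infinite volume. It is the same for free and for monochromatic boundary conditions \cite[Section 5.1]{Gr}.

Throughout, $c$ and $C$ are positive absolute constants which may change from line to line, and $q$ is an integer larger than an absolute constant $q_0$. Other dependences are shown by subscripts.

\subsection{Main results}

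We say that a Gibbs state $\mu$ of the Potts model on $\Z^3$ \emph{has a film of thickness $n$} if it is invariant under horizontal translations and
\begin{equation}\label{film}
\begin{aligned}
\mu(\sigma_z=1)&\ge1-q^{-c}&&\text{for }z_3>n,\\
\mu(\sigma_z=\sigma_{z'})&\le q^{-c}&&\text{for }1\le z_3\le n\text{ and }z'\sim z,\\
\mu(\sigma_z=2)&\ge1-q^{-c}&&\text{for }z_3\le0.
\end{aligned}
\end{equation}

\begin{theorem}\label{main}
For every $q\ge q_0$ there are a sequence $\infty=\beta_0>\beta_1>\beta_2>\cdots$ converging to $\beta_c$ and integers $0=n_0<n_1<n_2<\cdots$ with the following properties. Set $n(\beta)=n_k$ for $\beta\in(\beta_{k+1},\beta_k]$.
\begin{itemize}
\item[(i)] The function $\tau$ is infinitely differentiable on each interval $(\beta_{k+1},\beta_k)$. For $k\ge1$ it has one-sided derivatives at $\beta_k$, and
\[
\partial^-\tau(\beta_k)-\partial^+\tau(\beta_k)\ge2.
\]
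\item[(ii)] For every finite $\beta\in[\beta_{k+1},\beta_k]$ there is a Gibbs state with a film of thickness $n_k$. In particular the thicknesses $n_{k-1}$ and $n_k$ coexist at $\beta_k$.
\item[(iii)] The limit $\tau(\beta_c+)$ exists. When $0<\beta-\beta_c\le q^{-C}$, both
\[
n(\beta)\qquad\text{and}\qquad\frac{\tau(\beta)-\tau(\beta_c+)}{\beta-\beta_c}
\]
lie between $c\,|\log(\beta-\beta_c)|/\log q$ and $C\,|\log(\beta-\beta_c)|/\log q$.
\end{itemize}
\end{theorem}

The second result gives rigidity, in the form used in \cite[Theorem 1]{GG}, in the whole ordered regime. The only change is the room left for the film.

\begin{theorem}\label{rigid}
Let $q\ge q_0$ and $\beta>\beta_c$. For every $L$ and every $z\in\gL\times\Z$,
\begin{align*}
\liminf_{H\to\infty}\bP^0_{L,H}(z\in\cC_1)&\ge1-q^{-c}\qquad\text{if }z_3>n(\beta),\\
\liminf_{H\to\infty}\bP^0_{L,H}(z\in\cC_2)&\ge1-q^{-c}\qquad\text{if }z_3\le-n(\beta).
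\end{align*}
In particular, no limit point of the Dobrushin measures, as $H\to\infty$ and then $L\to\infty$, is translation invariant.
\end{theorem}

\begin{rem}
We expect that $n_k=k$, so that each transition adds exactly one layer. We do not prove this, and we make no attempt to estimate $q_0$.
\end{rem}

\subsection{Organization of the proof}

Section \ref{tools} collects the tools and sums out the stable bulk contours. In Section \ref{road} we state the central technical result, Theorem \ref{stab}, together with three propositions, and we deduce the main theorems from them. Theorem \ref{stab} is proved in Section \ref{proofstab}. Section \ref{conseq} draws its consequences for the measure and for the derivative of $\tau$. Section \ref{diverge} proves that the two sides of the film repel each other.

\section{Technical preliminaries}\label{tools}

\subsection{Contour representation}\label{contours}

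Contour models are used twice, in the bulk and along the interface. In Sections \ref{contours}--\ref{truncated} the dimension is therefore $d\in\{2,3\}$.

Two sites are \emph{$*$-adjacent} if their $\ell^\infty$ distance is $1$. The word ``connected'' without a star refers to nearest neighbors. For $A\subset\Z^d$, let $A^+$ be the set of sites at $\ell^\infty$ distance at most $1$ from $A$. Set $A^\circ=\{x:\{x\}^+\subset A\}$ and $\partial A=A\setminus A^\circ$.

A \emph{polymer} is a finite, non-empty, $*$-connected set. At most $C^k$ polymers of size $k$ contain a given site. Two polymers are \emph{compatible} if their $\ell^\infty$ distance is at least $2$. The \emph{holes} of a polymer $A$ are the finite connected components of $A^c$, and $\bar A$ is the union of $A$ and its holes. The \emph{width} $\wid(A)$ is the number of values taken on $A$ by the first coordinate. Every coordinate line that meets $\bar A$ meets $A$, so
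\begin{equation}\label{iso}
|\bar A|\le\wid(A)|A|\le|A|^2 .
\end{equation}
A finite set $V$ is \emph{full} if $V^c$ is $*$-connected. Holes are full. If $V$ is full and $A\subset V^\circ$, then $\bar A\subset V^\circ$.

\begin{theorema}[{\cite{Ti}}]\label{ring}
If $A$ is a polymer and $I$ is a connected component of $A^c$, then $I\cap A^+$ is connected.
\end{theorema}

We call these sets the \emph{rings} of $A$. The \emph{outer ring} is the one in the infinite component.

A \emph{contour model} has a countable set of spins, some of which are called \emph{ground spins}. Configurations are subject to translation invariant nearest-neighbor constraints. These allow the constant ground configurations, and they forbid two different ground spins to be neighbors. A site whose spin is not a ground spin is a \emph{defect}.

A \emph{contour} $\gamma$ is a configuration whose defects form a polymer, its \emph{support}. It takes a constant value $m(\gamma,I)$ on each hole $I$. Its value near infinity is its \emph{type}. By Theorem \ref{ring}, a finite $*$-component $A$ of the defects of any configuration defines a unique contour with support $A$ which agrees with the configuration on $A^+$. This contour is \emph{external} if it does not lie in a hole of another one.

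Given energies $e_m$ for the ground spins and translation invariant weights $\rho(\gamma)\ge0$, set for full $V$
\[
Z_m(V)=\sum_{\xi=m\text{ off }V^\circ}\ \prod_{x\in V:\ \xi_x\text{ ground}}e^{-e_{\xi_x}}\prod_{\gamma\text{ contour of }\xi}\rho(\gamma),
\]
and, with a sum over the contours of type $m$ and support $A$,
\begin{equation}\label{K}
K_m(A)=e^{e_m|A|}\sum_\gamma\rho(\gamma)\prod_{I\text{ hole of }A}\frac{Z_{m(\gamma,I)}(I)}{Z_m(I)}.
\end{equation}
Summing over external contours and iterating inside their holes gives
\begin{equation}\label{poly}
Z_m(V)=e^{-e_m|V|}\sum_{\cA}\prod_{A\in\cA}K_m(A),
\end{equation}
where $\cA$ ranges over the compatible families of polymers in $V^\circ$. The supports of the external contours have the same law as the outermost polymers of $\cA$. This yields the Peierls bound
\begin{equation}\label{peierls}
\mathrm{Prob}(A\text{ is the support of an external contour})\le K_m(A).
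\end{equation}
If a further condition is imposed on the configuration in $\bar A$, then \eqref{peierls} holds with the sums in the numerator of \eqref{K} restricted accordingly.

\subsection{Cluster expansion}

A \emph{cluster} $\mathbf C$ is a finite multiset of polymers with $*$-connected union. Let $\ell(\mathbf C)$ be the sum of their sizes.

\begin{theorema}[{\cite{KP}, \cite[Chapter 5]{FV}}]\label{clus}
There are an absolute constant $\kappa_1$ and translation invariant coefficients $\varphi(\mathbf C)$ with
\[
\sum_{\mathbf C:\,0\in\bigcup\mathbf C}|\varphi(\mathbf C)|e^{-\kappa_1\ell(\mathbf C)}\le1
\]
such that the following holds. If $0\le K(A)\le e^{-\kappa_1|A|}$ for all $A$, then the logarithm of the partition function of any finite set of polymers equals $\sum_{\mathbf C}\varphi(\mathbf C)\prod_{A\in\mathbf C}K(A)$, summed over the clusters made of these polymers.
\end{theorema}

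Let $K$ be translation invariant, with $0\le K(A)\le e^{-\kappa|A|}$ and $\kappa$ large. Let $\Phi(X)$ be the sum of the terms for which $\bigcup_{A\in\mathbf C}\bar A^+=X$. Let $\pi$ be the projection which forgets the last coordinate, and put $\|X\|=\mathrm{diam}(X)+|\pi X|$. The sets $X$ which occur are connected. They satisfy $|X|\le C\ell(\mathbf C)^2$ and, since $\pi\bar A=\pi A$, also $\|X\|\le C\ell(\mathbf C)$. Hence
\begin{equation}\label{decay}
\sum_{X\ni0}|\Phi(X)|e^{c\kappa\|X\|}\le1 .
\end{equation}
For any finite $U$, the polymers with $\bar A^+\subset U$ have partition function $\exp\sum_{X\subset U}\Phi(X)$, and
\begin{equation}\label{press}
\Big|\sum_{X\subset U}\Phi(X)-p(K)|U|\Big|\le|\partial U|,\qquad p(K):=\sum_{X\ni0}\frac{\Phi(X)}{|X|}.
\end{equation}
The pressure $p(K)$ is non-decreasing in $K$ and lies in $[0,e^{-c\kappa}]$.

\subsection{Truncated weights}\label{truncated}

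Assume that $\underline e=\inf_me_m$ is finite and that, for all $m$ and $A$,
\begin{equation}\label{hyp}
\sum_{\gamma\text{ of type }m\text{ and support }A}\rho(\gamma)\le e^{-(\kappa+\underline e)|A|}.
\end{equation}
Define
\[
\hat K_m(A)=\min\big(K_m(A),e^{-\kappa|A|/2}\big),\qquad f_m=e_m-p(\hat K_m),\qquad f=\inf_mf_m .
\]
A ground spin $m$ is \emph{stable} if $f_m=f$. The next statement is Zahradn\'\i k's theorem \cite{Za}. We need it with infinitely many ground spins, so a proof is given in Appendix \ref{app}.

\begin{proposition}\label{PS}
If $\kappa$ exceeds an absolute constant, then for all $m$ and all full $V$,
\[
e^{-f_m|V|-|\partial V|}\le Z_m(V)\le e^{-f|V|+|\partial V|}.
\]
If $m$ is stable, then $K_m=\hat K_m$.
\end{proposition}

\subsection{Monotonicity and correlation inequalities}

Put $v=e^\beta-1$. For edge weights $v_\sa\ge0$ on a finite graph and a set of sites $T$, let
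\[
Z^T=\sum_\omega q^{k_T(\omega)}\prod_{\sa\in\omega}v_\sa .
\]
Here $\omega$ is the set of open edges and $k_T$ counts the open clusters which avoid $T$. Let $\phi^T$ be the associated random-cluster measure, and $\phi^T(\sa)$ the probability that $\sa$ is open. By the FKG inequality, $\phi^T$ is stochastically increasing in $T$ and in the weights \cite{Gr}. Thus, for $T\subset T'$,
\begin{equation}\label{ratio}
v_\sa\,\partial_{v_\sa}\log(Z^{T'}/Z^T)=\phi^{T'}(\sa)-\phi^T(\sa)\ge0 .
\end{equation}
We write $Z^T(S)$ and $\phi^T_S$ for the graph induced on $S$, with all weights equal to $v$. Decomposing according to the cluster of $T_1$ gives
\begin{equation}\label{dec}
\cZ^n_{L,H}=\sum_{S\supset T_1,\ S\cap T_2=\emptyset}\mathsf w(S)Z^{T_2}(B\setminus S),\qquad
Z^{T_1}(B)=\sum_{S\supset T_1}\mathsf w(S)Z^{\emptyset}(B\setminus S).
\end{equation}
Here $\mathsf w(S)$ is the sum of $v^{|\omega|}$ over the edge sets in $S$ which join every site of $S$ to $T_1$. The same formulas hold with $T_1$ and $T_2$ exchanged.

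\begin{theorema}[{\cite[Theorem 2.1]{BHK}}]\label{bhk}
Condition a random-cluster measure with $q\ge1$ on a finite graph on the event that two given vertices are not connected. Then any two increasing functions of the cluster of the first vertex are non-negatively correlated.
\end{theorema}

\begin{lemma}\label{compare}
For all $n$ and $z\in B$ we have $\bP^0_{L,H}(z\in\cC_1)\ge\bP^n_{L,H}(z\in\cC_1)$.
\end{lemma}

\begin{proof}
Let $T_1'\supset T_1$ be the upper boundary for $n=0$. By \eqref{dec}, the density of the law of $\cC_2$ under $\bP^0_{L,H}$, with respect to its law under $\bP^n_{L,H}$, is proportional to
\[
\ind\{S\cap T_1'=\emptyset\}\,Z^{T_1'}(B\setminus S)/Z^{T_1}(B\setminus S).
\]
This is non-increasing in $S$ by \eqref{ratio}. Contract each of $T_1,T_2$ to a vertex and apply Theorem \ref{bhk}. It shows that $\cC_2$ is stochastically smaller under $\bP^0_{L,H}$. Given $\cC_2=S$, the probability of $z\in\cC_1$ is $\ind\{z\notin S\}\phi^{T_1}_{B\setminus S}(z\leftrightarrow T_1)$. This is non-increasing in $S$ and non-decreasing in $T_1$.
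\end{proof}

The next lemma says that the influence of a boundary condition cannot drop abruptly from one edge to the next.

\begin{lemma}\label{harnack}
Give the edges of $B$ weights in $[1,q]$ and set $\Delta(\sa)=\phi^T(\sa)-\phi^\emptyset(\sa)$. If $\sa,\sa'$ are perpendicular edges with a common endpoint, then $\Delta(\sa)\ge q^{-C}\Delta(\sa')$.
\end{lemma}

\begin{proof}
Couple $\omega\sim\phi^\emptyset$ and $\omega'\sim\phi^T$ so that $\omega\subset\omega'$. They differ at $\sa'$ with probability $\Delta(\sa')$. Resampling an edge in both configurations, with a common uniform variable, preserves the two laws and the order.

Let $x$ be the common endpoint. Resample the other two sides of the square spanned by $\sa,\sa'$, and the at most four other edges at $x$. With conditional probability at least $(q+1)^{-6}$, the two sides are open and the other edges are closed in both configurations. If moreover $\omega,\omega'$ differ at $\sa'$, the endpoints of $\sa$ are joined without $\sa$ in $\omega'$, but not in $\omega$. Resampling $\sa$ then creates a disagreement with probability $\frac{v_\sa}{v_\sa+1}-\frac{v_\sa}{v_\sa+q}\ge\frac15$.
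\end{proof}

\subsection{Contour decomposition for the bulk phases}

Write $v=e^{2\theta}$ and $\theta_q=\frac16\log q$. We encode colors and edges in a single spin $\xi_z$. It records which of the six half-edges at $z$ are open and, unless all are closed, the color of $z$. The constraints are that the two halves of an edge agree, and that open edges join equal colors. Let $b(\xi_z)$ be the number of closed half-edges, and
\[
w(\xi_z)=e^{-\theta b(\xi_z)}q^{\ind\{b(\xi_z)=6\}}.
\]
The ground spins are $0$, an isolated site, and $m\in\{1,\dots,q\}$, a site of color $m$ with six open edges. The product of the weights $w$ defines a contour model with $e_0=6(\theta-\theta_q)$ and $e_m=0$ for $m\ge1$. Its contour weights are $\rho(\gamma)=e^{-\theta b(\gamma)}$, where $b(\gamma)$ is the sum of $b$ over the support.

Let $\theta_c$ correspond to $\beta_c$. From now on our parameter is
\[
t=\theta-\theta_c .
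\]

\begin{lemma}\label{bulk}
We have $|\theta_c-\theta_q|\le1$. For $t\ge0$, the bound $K_m(A)\le e^{-\theta|A|/4}$ holds if $m\ge1$, and also if $m=0$ and $t\,\wid(A)\le2$. At $t=0$ we have $e_0-p(K_0)+p(K_1)=0$.
\end{lemma}

\begin{proof}
Let $\theta\ge\theta_q-1$. The edges of a contour with support $A$ are determined by the half-edges at the sites of $A$. A finite open cluster with at least two sites has at least ten closed half-edges, all at defects. So the number of colorings is at most $q^{b(\gamma)/10}\le e^{0.6(\theta+1)b(\gamma)}$. Since $b(\gamma)\ge|A|$, the sum in \eqref{hyp} is at most $e^{-\theta|A|/3}$.

Apply Proposition \ref{PS} on $[\theta_q-1,\theta_q+1]$, with $\kappa=(\theta_q-1)/3$. The function $f_0-f_1$ is continuous and equals $e_0+O(q^{-c})$, so it vanishes at some $\theta^*$. At $\theta^*$ all ground spins are stable. By \eqref{peierls}, the free measure then has no infinite cluster. Under the boundary condition $1$, with probability close to one the origin lies in no set $\bar A$. It is then joined to infinity, because external contours can be bypassed along their outer rings. Hence $\theta^*=\theta_c$.

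The sums $Z_0(V)$ and $Z_1(V)$ correspond to the free and wired random-cluster measures on $V^\circ$. The derivative of $\log Z_m(V)$ is minus the mean of $\sum_{z\in V}b(\xi_z)$. By FKG, $0\le\partial_\theta\log(Z_1(V)/Z_0(V))\le6|V|$. Integrating from $\theta_c$,
\[
-2|\partial V|\le\log\frac{Z_1(V)}{Z_0(V)}\le2|\partial V|+6t|V|.
\]
By \eqref{K}, $K_m(A)\le\exp\big((C-\theta/3)|A|+6t|\bar A|\ind\{m=0\}\big)$. We conclude with \eqref{iso}.
\end{proof}

Note that $dt/d\beta\in[\frac12,1]$ for $\beta\ge\beta_c$. Fix a cutoff $R>0$ and let $0\le t\le2/R$. At $t=0$ we also allow $R=\infty$. A contour is \emph{soft} if its type is not $0$, or if its width is at most $R$. Let $\Phi_m$ and $p_m$ be the potential and the pressure of the weights $K_m$ restricted to soft contours. By symmetry $\Phi_m=\Phi_1$ for $m\ge1$.

The derivatives of $\log Z_m(I)$ are cumulants of a variable bounded by $6|I|$. Therefore $|\partial_t^kK_m(A)|\le C_k|A|^{2k}K_m(A)$, and Theorem \ref{clus} gives
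\begin{equation}\label{phider}
\sum_{X\ni0}|\partial_t^k\Phi_m(X)|\,q^{c\|X\|}\le C_k\qquad(k\ge0).
\end{equation}
The cost per site of the disordered phase is
\[
\delta(t)=\delta_R(t):=e_0-p_0+p_1 .
\]
The cutoff affects $\Phi_0(X)$ only when $\|X\|\ge R$. So $0\le\delta(0)\le q^{-c\max(1,R)}$, and on the interval $J_R:=(\frac1{2R},\frac2R)$ we have
\begin{equation}\label{delta}
|\delta'-6|\le q^{-c},\qquad 5t\le\delta\le8t,\qquad|\delta_R'-\delta_{R'}'|\le t\ \text{ on }J_R\cap J_{R'} .
\end{equation}

\subsection{Rewriting partition functions}\label{rewrite}

For $s=(j,n)\in\Z\times\Z_+$, let $\zeta^s$ be the following configuration. Sites with $z_3\le j$ have color $2$, sites with $z_3>j+n$ have color $1$, and the other sites are isolated. All edges inside the two colored half-spaces are open. The defects of $\zeta^s$ form two \emph{sheets}, at heights $j$ and $j+n+1$. We write $\zeta^n$ for $\zeta^{(0,n)}$. The configuration $\zeta^\uparrow$ is obtained from $\zeta^n$ by making the lower half-space isolated. The configuration $\zeta^\downarrow$ is obtained by doing so with the upper one.

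Let $\zeta$ be one of $\zeta^n,\zeta^\uparrow,\zeta^\downarrow,0,1$, and let $o$ be the number of its open edges which leave $B$. Then
\begin{equation}\label{ES}
v^{3|B|-o/2}\sum_{\xi=\zeta\text{ off }B}\ \prod_{z\in B}w(\xi_z)
\end{equation}
equals $\cZ^n_{L,H}$, $Z^{T_1}(B)$, $Z^{T_2}(B)$, $Z^\emptyset(B)$ and $\cZ^{\rm ord}_{L,H}$ respectively. In the first case the associated measure is $\bP^n_{L,H}$, once the isolated sites are given independent uniform colors.

A \emph{skeleton} is a configuration without soft contours. To obtain the skeleton of $\xi$, take the soft contours for which $\bar A$ is maximal, and replace $\xi$ on each such $\bar A$ by the type of the contour. We say that these sets are \emph{erased}. What remains consists of the infinite components of defects and of some contours of type $0$ and width larger than $R$.

Given the skeleton $\eta$, the erased contours of type $m$ are mutually external and satisfy $\bar A^+\subset B^+\cap\{\eta=m\}$. There is no other constraint. A contour of type $0$ inside a soft contour of type $0$ is itself soft, so the iteration that gave \eqref{poly} applies. Set $\Phi(X,\eta)=\Phi_m(X)$ if $\eta$ equals the ground spin $m$ on $X$, and $\Phi(X,\eta)=0$ if $X$ contains a defect. The configurations with skeleton $\eta$ have total weight
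\begin{equation}\label{skel}
\prod_{z\in B}w(\eta_z)\ \exp\sum_{X\subset B^+}\Phi(X,\eta).
\end{equation}

Let $W_B(\eta)$ be \eqref{skel} divided by its value at $\zeta$. Define
\[
\Psi(X,\eta)=\frac1{|X|}\sum_{z\in X:\ \eta_z\text{ ground}}\Phi_{\eta_z}(X)-\Phi(X,\eta).
\]
Set $h(0)=\delta$, $h(m)=0$ for $m\ge1$, and $h=\theta b+p_1$ at defects. Then
\begin{multline}\label{W}
-\log W_B(\eta)=\sum_z\big[h(\eta_z)-h(\zeta_z)\big]+\sum_X\big[\Psi(X,\eta)-\Psi(X,\zeta)\big]\\
+\sum_{X\not\subset B^+}\big[\Phi(X,\eta)-\Phi(X,\zeta)\big].
\end{multline}
As $H\to\infty$, $W_B(\eta)$ tends to a limit $W_\gL(\eta)$, which is given by the same formula with $B=\gL\times\Z$.

Let $E(\eta)$ be the number of closed half-edges at the defects of $\eta$ in $\gL\times\Z$, minus the same number for $\zeta$. Let $D(\eta)=\sum_z(\ind\{\eta_z=0\}-\ind\{\zeta_z=0\})$. A set $X$ contributes to the last two sums in \eqref{W} only if it meets $B$ and contains a defect of $\eta$ or of $\zeta$. Indeed, without such a defect both configurations are constant on $X$, and they agree outside $B$. By \eqref{phider}, uniformly in $H\le\infty$,
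\begin{equation}\label{Wsimple}
\log W_B=-\theta E-\delta D+\mathcal E,\qquad|\partial_t^k\mathcal E|\le C_kq^{-c}(E+|\gL|).
\end{equation}
Finally, the energy of a flat film per unit area is
\begin{equation}\label{eps}
\epsilon_n=2(\theta+p_1)+n\delta+g_n,\qquad g_n=\sum_{X:\,0\in\pi X}\frac{\Psi(X,\zeta^n)}{|\pi X|},\qquad|\partial_t^kg_n|\le C_kq^{-c}.
\end{equation}

\section{Organization of the proof of Theorems \ref{main} and \ref{rigid}}\label{road}

\subsection{Stable films and consequences}

Let $t\in J_R$. Consider the skeletons which equal $\zeta^n$ outside a finite subset of $\gL\times\Z$, and set
\[
Q^n_\gL=\sum_\eta W_\gL(\eta),\qquad\Xi^n_\gL=e^{-\epsilon_n|\gL|}Q^n_\gL,\qquad\mathbb P^n_\gL(\eta)=\frac{W_\gL(\eta)}{Q^n_\gL}.
\]

\begin{theorem}\label{stab}
For all $R>0$ and $t\in J_R$ there are a number $\tf$ and a non-empty set of integers, called the stable thicknesses, such that the following holds.
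\begin{itemize}
\item[(i)] For all $n$ and $L$, $\log\Xi^n_\gL\le-\tf|\gL|+CL$. If $n$ is stable, then also $\log\Xi^n_\gL\ge-\tf|\gL|-CL$.
\item[(ii)] If $n$ is stable, then $nt\le q^{-c}$ and $\mathbb E^n_\gL[E+|D|]\le q^{-c}|\gL|$. Moreover, for each $x\in\gL$, we have $\eta=\zeta^n$ on $\{x\}\times\Z$ with $\mathbb P^n_\gL$-probability at least $1-q^{-c}$.
\item[(iii)] If $n$ is stable on an open subinterval of $J_R$, then $\tf$ is infinitely differentiable there.
\end{itemize}
\end{theorem}

We now view $\tau$ as a function of $t$. The next two propositions are proved in Section \ref{conseq}, and the third in Section \ref{diverge}.

\begin{proposition}\label{meas}
For $t\in J_R$, the limit \eqref{tau} exists and equals $\tf$. Let $n$ be stable and $z\in\gL\times\Z$. For $H$ large, the following event has $\bP^n_{L,H}$-probability at least $1-q^{-c}$: we have $\xi_z=\zeta^n_z$ and, if $z_3>n$, also $z\in\cC_1$.
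\end{proposition}

\begin{proposition}\label{slope}
If $n$ is stable at $t\in J_R$, there is a number $a$ with $|a-2-n\delta'(t)|\le q^{-c}$ such that
\[
\tau(t')\le\tau(t)+a(t'-t)+C_R(t'-t)^2\qquad\text{for all }t'\in J_R .
\]
\end{proposition}

\begin{proposition}\label{repel}
There is a number $\tau_0$, depending only on $q$, with the following property. If $0<t\le c$, $R=1/t$ and $n$ is stable, then
\[
q^{-C(n+1)}-C\sqrt t\ \le\ \tau(t)-2\tau_0\ \le\ Ct\Big(1+\frac{|\log t|}{\log q}\Big).
\]
\end{proposition}

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{slope}, $\tau(t)-C_Rt^2$ has a supporting line from above at every point of $J_R$, so it is concave. Thus the one-sided derivatives of $\tau$ exist, and $\partial^+\tau\le a\le\partial^-\tau$. They are the one-sided limits of $\tau'$ along points of differentiability, and at such points $\tau'=a$. Hence there are integers $n^+(t)\le n^-(t)$ such that
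\begin{equation}\label{window}
\Big|\frac{\partial^\pm\tau(t)-2}{\delta'(t)}-n^\pm(t)\Big|\le\frac1{20},\qquad t\,n^\pm(t)\le q^{-c}.
\end{equation}
Every stable thickness lies between $n^+(t)$ and $n^-(t)$. By the last bound in \eqref{delta}, $n^\pm$ do not depend on $R$. So they are defined on $(0,\infty)$.

The function $n^+$ is integer valued and right-continuous, with left limits $n^-\ge n^+$. It is therefore a non-increasing step function, with finitely many jumps in each compact subset of $(0,\infty)$. It vanishes for $t>q^{-c}$. By Proposition \ref{repel}, a stable $n$ satisfies $q^{-C(n+1)}\le C\sqrt t$ for small $t$. Hence
\begin{equation}\label{nlow}
n^-(t)\ge c\,|\log t|/\log q\qquad\text{for }t\le q^{-C}.
\end{equation}
So there are infinitely many jumps. Let $\beta_1>\beta_2>\cdots$ be the corresponding inverse temperatures and $n_k$ the value of $n^\pm$ on $(\beta_{k+1},\beta_k)$. Then $n(\beta)=n^-(t)$.

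On $(\beta_{k+1},\beta_k)$ the only possible stable thickness is $n_k$. So $\tau$ is smooth there, by Theorem \ref{stab}(iii). At a jump, \eqref{window} and \eqref{delta} give $\partial_t^-\tau-\partial_t^+\tau\ge5$. This proves (i).

For $\beta\in(\beta_{k+1},\beta_k)$, take a limit point of the law of $\sigma$ under $\bP^{n_k}_{L,H}$, as $H\to\infty$ and then $L\to\infty$. Then take a limit point of its averages over horizontal translations. This is a Gibbs state. It satisfies \eqref{film} by Proposition \ref{meas}, because isolated sites have independent uniform colors. Limit points of these states as $\beta$ tends to an endpoint complete the proof of (ii).

Proposition \ref{repel} shows that $\tau(0+)=2\tau_0$. By \eqref{window} and monotonicity, $\tau'\ge5n^-(t)$ almost everywhere on $(0,t)$. Hence
\[
5t\,n^-(t)\le\tau(t)-\tau(0+)\le Ct\big(1+|\log t|/\log q\big).
\]
Together with \eqref{nlow}, this gives (iii).
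\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Take $R=1/t$ and a stable $n$, so that $n\le n(\beta)$. Lemma \ref{compare} and Proposition \ref{meas} give the first bound. The second follows by the reflection $z_3\mapsto1-z_3$.
\end{proof}

\section{Proof of Theorem \ref{stab}}\label{proofstab}

We turn skeletons into a contour model on $\Z^2$ whose spins are entire columns. In this section $t\in J_R$, and every configuration equals some $\zeta^s$ outside a finite set. For $s=(j,n)$ we put $\epsilon_s=\epsilon_n$.

\subsection{Counting skeletons}\label{count}

The column above $x\in\Z^2$ is \emph{flat of type $s$} if it equals a column of $\zeta^s$. It is \emph{bad} if it is not flat. Two neighboring flat columns have the same type, because of the horizontal edges between them.

Let $E_x+2$ be the number of closed half-edges at the defects of the column, and let $M_x$ be its number of isolated sites. The column contains two maximal infinite vertical open rays, of colors $1$ and $2$. Each ends at a closed half-edge, so $E_x\ge0$. If $E_x=0$, all other edges at the rays are open and all sites between the rays are isolated. Thus $E_x=0$ exactly for flat columns. We write $E_A=\sum_{x\in A}E_x$ and $E=E_{\Z^2}$, in agreement with Section \ref{rewrite}. Let $M^*$ be the sum of $M_x$ over the bad columns.

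If exactly one of two horizontal neighbors is isolated, the other is a defect with a closed horizontal half-edge. So for a segment $I$ of a row of $\Z^2$, with endpoints $x$ and $y$,
\begin{equation}\label{lip}
|M_x-M_y|\le E_I .
\end{equation}

\begin{lemma}\label{flat}
The defects of a flat column belong to infinite $*$-components of defects.
\end{lemma}

\begin{proof}
Suppose that the upper defect $z$ lies in a finite component $A$. The site above $z$ is in the outer ring of $A$, so this ring carries the ground spin $1$. The site just below the lowest point of $A$ in this column is also in the outer ring. But no site below $z$ has color $1$, which is a contradiction. The lower defect is treated in the same way.
\end{proof}

The next lemma is where the instability of the film is handled. A contour which is not soft may float at any height in the film. The cost $\delta$ per disordered site limits it to about $R$ heights, and its size pays for this choice.

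\begin{lemma}\label{entropy}
Fix $s$, a polymer $A\subset\Z^2$ and $k\ge0$. Then
\[
\sum_\eta e^{-\delta M^*(\eta)}\le C^{|A|}e^{2\theta k/3}.
\]
The sum is over the skeletons which equal $\zeta^s$ outside a finite set, have all their bad columns in $A$, and satisfy $E=k$.
\end{lemma}

\begin{proof}
Let $F$ be the set of defects above $A^+$, so that $|F|\le k+18|A|$. The set $F$ and the half-edges at its sites determine all edges above $A^+$. They also determine the type of the flat columns above each component of $A^c$. Each column has two closed half-edges in infinite open clusters. Hence there are at most $k/10$ finite clusters with more than one site. So at most $64^{|F|}e^{0.6(\theta+1)k}$ skeletons share the same $F$. It remains to show that
\begin{equation}\label{sumF}
\sum_F\ \max_{\eta}e^{-\delta M^*(\eta)}\le C^{k+|A|},
\end{equation}
where the maximum is over the skeletons with the given $F$.

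Fix $x_0$ in the outer ring of $A$. The two defects above $x_0$, which we call the \emph{roots}, are determined by $s$. We claim that every $z\in F$ which lies in an infinite component of defects is $*$-connected to a root within $F$. Take a $*$-path of defects from $z$ to infinity. Each excursion of this path out of $F$, endpoints included, lies above a single component $I$ of $A^c$. Above $I$ the defects form two horizontal sheets, and the path can change sheet only if they are adjacent. By Theorem \ref{ring}, a finite excursion can be replaced by a path above $I\cap A^+$. The infinite excursion starts above the outer ring and can be replaced by a path to a root. This proves the claim.

By Lemma \ref{flat}, each finite component of defects lies in bad columns, and hence in $F$. It has type $0$ and more than $R$ sites. Choose one of its highest sites. Directly above this site there is a run of $r\ge1$ isolated sites, followed by a defect. We join the two defects by a \emph{jump}. Jumps lead strictly upward, so every site of $F$ is joined to a root by jumps and $*$-edges. The runs are disjoint and lie in bad columns. There are at most $|F|/R$ of them. Therefore
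\[
e^{-\delta M^*}\le\prod_{\rm jumps}e^{-\delta r}\le e^{|F|}\prod_{\rm jumps}\frac{e^{-\delta r}}R,
\qquad\text{and}\qquad\sum_{r\ge1}\frac{e^{-\delta r}}R\le\frac1{\delta R}\le\frac25
\]
by \eqref{delta}. Give weight $1$ to each $*$-edge of $\Z^3$, and weight $e^{-\delta r}/R$ to each vertical jump over $r$ sites. The total weight at a site is at most $27$. So the trees with $m$ vertices and a given root have total weight at most $C^m$. Each $F$ is spanned by two rooted trees, and \eqref{sumF} follows.
\end{proof}

\subsection{A contour model for the columns}\label{columns}

For finite connected $A\subset\Z^2$, put $G(A,\eta)=\sum_{X:\pi X=A}\Psi(X,\eta)$. Let $s(x)$ denote the type of a flat column $x$. For the boundary condition $\zeta^s$ outside $\gL\times\Z$, define
\begin{align*}
U(A,\eta)&=-G(A,\eta)+\frac1{|A|}\sum_{x\in A\text{ flat}}G(A,\zeta^{s(x)}),\\
U^\partial(A,\eta)&=-\ind\{A\not\subset\gL^+\}\sum_{X:\pi X=A}\big[\Phi(X,\eta)-\Phi(X,\zeta^s)\big].
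\end{align*}
Both vanish when $E_A=0$. Otherwise there are at most $3|A|E_A$ defects above $A$. By \eqref{phider} there is an absolute $c_1>0$ such that
\begin{equation}\label{U}
|\partial_t^kU(A,\eta)|+|\partial_t^kU^\partial(A,\eta)|\le C_kE_A\,q^{-2c_1|A|}.
\end{equation}
Following a device from \cite{DKS}, we make the interaction non-negative. Set $U^+(A,\eta)=U(A,\eta)+E_Aq^{-c_1|A|}$. Both $U^+$ and $U^++U^\partial$ lie between $\frac12E_Aq^{-c_1|A|}$ and $2E_Aq^{-c_1|A|}$. The added terms sum to $\lambda E$, where $\lambda=\sum_{A\ni0}q^{-c_1|A|}$.

Let $\mathsf r:\Z^2\to\gL$ be the nearest point projection. For connected $A'\subset\gL$, let
\[
U_\gL(A',\eta)=\sum_{A:\ \mathsf r(A)=A'}(U^++U^\partial)(A,\eta).
\]
This depends only on $s$ and on the columns of $\eta$ above $A'$. It equals $U^+(A',\eta)$ if $A'\subset\gL^\circ$. Since $|A|\ge|A'|$ and $A\cap\gL\subset A'$, we also have
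\begin{equation}\label{UL}
0\le U_\gL(A',\eta)\le E_{A'}\,q^{-c_1|A'|/2}.
\end{equation}
Set $\varepsilon_x=\epsilon_{s(x)}$ for a flat column, and $\varepsilon_x=\lambda E_x+\sum_{z:\pi z=x}h(\eta_z)$ for a bad one. Then \eqref{W} becomes
\begin{equation}\label{W2}
e^{-\epsilon_s|\gL|}W_\gL(\eta)=e^{-\sum_{x\in\gL}\varepsilon_x}\prod_{A'\subset\gL}e^{U_\gL(A',\eta)}
=e^{-\sum_{x\in\gL}\varepsilon_x}\sum_{\cA}\prod_{A'\in\cA}\big(e^{U_\gL(A',\eta)}-1\big),
\end{equation}
where $\cA$ ranges over all families of connected subsets of $\gL$.

Given $(\eta,\cA)$, we \emph{mark} the bad columns and the columns covered by $\cA$. A planar spin is a column together with its mark. The ground spins are the unmarked flat columns, with energies $\epsilon_s$. A planar contour $Y$, with support $A$ and underlying configuration $\eta$, has weight
\[
\rho(Y)=\ind\{\eta\text{ is a skeleton}\}\,e^{-\sum_{x\in A}\varepsilon_x}\sum_\cA\prod_{A'\in\cA}\big(e^{U^+(A',\eta)}-1\big).
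\]
Here $\cA$ ranges over the families of connected subsets of $A$ which cover its flat columns. For contours in $\gL$, let $\tilde\rho$ be defined in the same way with $U_\gL$ in place of $U^+$. It differs from $\rho$ only if the support meets $\partial\gL$.

By Lemma \ref{flat}, each finite component of three-dimensional defects lies above the support of a single planar contour. So a configuration is a skeleton if and only if each of its planar contours is one. By \eqref{W2}, $\Xi^n_\gL$ is therefore the partition function of the marked configurations in $\gL$, with boundary condition $s=(0,n)$ and contour weights $\tilde\rho$. We extend $\mathbb P^n_\gL$ to marked configurations.

Let us check \eqref{hyp}. By \eqref{eps}, $\underline\epsilon=\inf_s\epsilon_s=2\theta+O(q^{-c})$. A bad column has $\varepsilon_x\ge2\theta+\theta E_x+\delta M_x$. The support $A$ contains at least $(|A|-E)_+$ flat columns. Put $y=q^{c_1/4}$. Using $1+u(e^x-1)\le e^{ux}$ for $u\ge1$, and then \eqref{UL}, we bound the sum over $\cA$ by
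\[
y^{-(|A|-E)_+}\exp\sum_{A'\subset A}y^{|A'|}E_{A'}q^{-c_1|A'|/2}\le y^{-(|A|-E)_+}e^E .
\]
Hence
\begin{equation}\label{rho}
\rho(Y)\le y^{-(|A|-E)_+}\exp\big(-(2\theta-1)|A|-(\theta-1)E-\delta M^*\big).
\end{equation}
By Lemma \ref{entropy} and $\theta\ge c\log q$, for every $s$, $A$ and $k$,
\begin{equation}\label{rhosum}
\sum_{Y\text{ of type }s\text{ and support }A,\ E(Y)=k}\rho(Y)\le e^{-\underline\epsilon|A|}q^{-c(|A|+k)}.
\end{equation}
Both bounds also hold for $\tilde\rho$. In particular Proposition \ref{PS} applies to $\rho$, with $\kappa=c\log q$.

\subsection{Proof of (i) and (ii)}\label{partone}

In the rest of this section $Z_s$, $K_s$ and $f_s$ refer to the planar model. By invariance under vertical translations, $f_s$ depends only on $n$. It equals $2\theta+n\delta+O(q^{-c})$. As $\delta>0$, the infimum $\tf$ is attained. We call the minimizers the \emph{stable thicknesses}. They satisfy $5nt\le n\delta\le q^{-c}$, and thus $\epsilon_n\le2\theta+1$.

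Contours which meet $\partial\gL$ are external. Decomposing according to the family $\Gamma$ of these contours gives
\[
\Xi^n_\gL=\sum_\Gamma Z_s(\gL_\Gamma)\prod_{Y\in\Gamma}\Big(\tilde\rho(Y)\prod_{I\text{ hole of }Y}Z_{m(Y,I)}(I)\Big).
\]
Here $\gL_\Gamma$ is $\gL$ without the supports and the holes of these contours. It is a full set. Apply the upper bound of Proposition \ref{PS} to each partition function, and then \eqref{rhosum}. Since $\tf\le\underline\epsilon$, we obtain
\[
\Xi^n_\gL\le e^{-\tf|\gL|+|\partial\gL|}\prod_{A:\,A\cap\partial\gL\ne\emptyset}\big(1+q^{-c|A|}\big)\le e^{-\tf|\gL|+CL}.
\]
If $n$ is stable, the term $\Gamma=\emptyset$ gives the lower bound. This proves (i).

Let $n$ be stable. Let $K(A;k)$ be the part of \eqref{K} which comes from the configurations in $\bar A$ with $E_{\bar A}=k$, using either $\rho$ or $\tilde\rho$ for the external contour. Proposition \ref{PS} and \eqref{rhosum} give $K(A;k)\le q^{-c|A|}$. On the other hand, \eqref{rho} and Lemma \ref{entropy}, applied to the polymer $\bar A$, give
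\begin{equation}\label{crude}
e^{\epsilon_n|\bar A|}\times\big(\text{weight of all marked configurations in $\bar A$ with $E=k$}\big)\le C^{|A|^2}e^{-\theta k/4}.
\end{equation}
Since $Z_s(I)\ge e^{-\epsilon_n|I|}$, the right-hand side also bounds $K(A;k)$. We use the first bound for $k\le|A|^2$ and the second for $k>|A|^2$. With \eqref{peierls}, this yields
\begin{equation}\label{tail}
\mathbb P^n_\gL(A\text{ supports an external contour},\ E_{\bar A}=k)\le K(A;k)\le q^{-c(|A|+\sqrt k)}.
\end{equation}
Outside the sets $\bar A$ of the external contours, all columns are those of $\zeta^n$. By \eqref{lip}, each such $\bar A$ contributes at most $(1+|A|)E_{\bar A}$ to $E+|D|$. Summing \eqref{tail} proves (ii).

\subsection{Proof of (iii)}

On the given interval, $\tf=\epsilon_n-p(K_s)$. By Theorem \ref{clus}, it is enough to prove
\begin{equation}\label{Kder}
|\partial_t^jK_s(A)|\le C_{j,R}\,q^{-c|A|}\qquad(j\ge1).
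\end{equation}
Write $K_s(A)=\mathcal N/\mathcal D$, with $\mathcal D=\prod_Ie^{\epsilon_n|I|}Z_s(I)\ge1$. Both $\mathcal N$ and $\mathcal D$ are sums of positive terms, indexed by pairs $(\eta,\cA)$ in $\bar A$. The index sets do not depend on $t$.

The function $x\mapsto\log((e^x-1)/x)$ has bounded derivatives of all positive orders. So \eqref{U} and the lower bound on $U^+$ give, for $E_{A'}\ge1$,
\[
\big|\partial_t^j\log(e^{U^+(A',\eta)}-1)\big|\le C_jE_{A'}^{\,j}\,q^{-c_1|A'|}.
\]
Also $|\partial_t^j\varepsilon_x|\le C_j(1+E_x+M_x)$, with $M_x\le n+E$ and $n\le R$. Hence the $j$-th derivative of each term is at most the term itself times a polynomial in $|A|+E$, which depends only on $j$ and $R$.

By \eqref{crude}, the differentiated sums converge uniformly. Splitting the sum at $E=|A|^2$ shows that $|\partial_t^j\mathcal D|/\mathcal D$ is at most polynomial in $|A|$. By \eqref{tail}, $|\partial_t^j\mathcal N|/\mathcal D\le C_{j,R}q^{-c|A|}$. These two bounds imply \eqref{Kder}. \qed

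\section{First consequences of stability}\label{conseq}

\subsection{Proof of Proposition \ref{meas}}

By \eqref{Wsimple}, $W_B\le C_{L,n,t}\,e^{-(\theta-1)E-\delta M^*}$ uniformly in $H$. This is summable by Lemma \ref{entropy} with $A=\gL$. By dominated convergence, $\sum_\eta W_B(\eta)\to Q^n_\gL$ as $H\to\infty$. Likewise, the law of the skeleton under $\bP^n_{L,H}$ tends to $\mathbb P^n_\gL$ in total variation.

The logarithm of the ratio of \eqref{skel} at $\zeta^n$ to \eqref{skel} at the constant configuration $1$ tends to
\[
-(2\theta+ne_0)|\gL|+\sum_{X:\,\pi X\subset\gL^+}\big[\Phi(X,\zeta^n)-\Phi_1(X)\big].
\]
By the definition of $\Psi$, the sum equals $(np_0-(n+2)p_1-g_n)|\gL|+O((n+1)L)$. So the whole expression is $-\epsilon_n|\gL|+O((n+1)L)$. With \eqref{ES},
\[
\lim_{H\to\infty}\log\big(\cZ^n_{L,H}/\cZ^{\rm ord}_{L,H}\big)=\log\Xi^n_\gL+O_{n,\beta}(L).
\]
The boundary conditions $0$ and $n$ differ at $8nL$ sites, so $\log(\cZ^0_{L,H}/\cZ^n_{L,H})=O_{n,\beta,q}(L)$. Taking $n$ stable and using Theorem \ref{stab}(i), we get $\tau=\tf$.

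Given the skeleton, $z$ lies in an erased set with probability at most $q^{-c}$, by \eqref{peierls} and Lemma \ref{bulk}. Suppose that it does not, and that the column of $z$ in the skeleton is that of $\zeta^n$. Then $\xi_z=\zeta^n_z$. If $z_3>n$, follow the vertical ray above $z$ and bypass each erased set along its outer ring. This gives an infinite open path of color $1$, which leaves $B$ through $T_1$. Theorem \ref{stab}(ii) completes the proof. \qed

\subsection{Proof of Proposition \ref{slope}}

For fixed $R$, the set of skeletons does not depend on $t$. By Jensen's inequality,
\[
\log\frac{\Xi^n_\gL(t')}{\Xi^n_\gL(t)}\ge-\big(\epsilon_n(t')-\epsilon_n(t)\big)|\gL|+\mathbb E^n_{\gL,t}\big[\log W_{\gL,t'}-\log W_{\gL,t}\big].
\]
Expand the right-hand side to second order, using \eqref{Wsimple}, \eqref{eps} and Theorem \ref{stab}(ii). It is at least
\[
-|\gL|\big(a_L(t'-t)+C(n+1)(t'-t)^2\big),\qquad\text{where }|a_L-2-n\delta'(t)|\le q^{-c}.
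\]
By Theorem \ref{stab}(i), the left-hand side is at most $(\tau(t)-\tau(t'))|\gL|+CL$. Let $a$ be a limit point of $(a_L)$, and recall that $n\le R$. \qed

\section{Repulsion between the two sheets: the proof of Proposition \ref{repel}}\label{diverge}

We compare the film with two independent order--disorder interfaces. The comparison takes place in a cylinder narrow enough for the disordered phase to be stable in it.

\subsection{A single sheet}

Define $Q^\uparrow_\gL$ and $\mathbb P^\uparrow_\gL$ as $Q^n_\gL$ and $\mathbb P^n_\gL$, but with the boundary condition $\zeta^\uparrow$. Let
\[
\epsilon^\uparrow=\theta+p_1+\sum_{X:\,0\in\pi X}\frac{\Psi(X,\zeta^\uparrow)}{|\pi X|},
\]
and let $\epsilon_*$ be its value for $t=0$ and $R=\infty$. The next lemma is a version of the rigidity theorem of \cite{MMRS}, in the form that we need.

\begin{lemma}\label{single}
Let $t=0$ and $R=\infty$. There is a number $\tau_0$ such that
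\[
\log Q^\uparrow_\gL=(\epsilon_*-\tau_0)|\gL|+O(L),\qquad\mathbb E^\uparrow_\gL[E]\le q^{-c}|\gL|,\qquad\mathbb E^\uparrow_\gL[e^E]\le C^{|\gL|}.
\]
A given column contains a defect at distance more than $l$ from the sheet of $\zeta^\uparrow$ with probability at most $2q^{-cl}$.
\end{lemma}

\begin{proof}
We repeat Sections \ref{count}--\ref{partone} with one sheet. The flat columns are now the vertical translates of a column of $\zeta^\uparrow$. A column has $E_x+1$ closed half-edges at its defects, and $2\theta$ is replaced by $\theta$. We have $\delta=0$, and skeletons have no finite components of defects. So the proof of Lemma \ref{entropy} needs no jumps, and it shows that $F$ is $*$-connected. All ground spins have energy $\epsilon_*$. By invariance under vertical translations they are all stable, with a common free energy $\tau_0$. Section \ref{partone} then gives the first two claims. The third follows from \eqref{Wsimple}, Lemma \ref{entropy} and $Q^\uparrow_\gL\ge1$.

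Let $Y_1,\dots,Y_r$ be the planar contours which contain $x$ in their support or in one of their holes, listed from the outside in. Let $A_i$ be their supports and $k_i=E(Y_i)$. The defects of $Y_i$ above $A_i^+$ form a $*$-connected set of at most $k_i+9|A_i|$ sites. So the defects above $x$ are within distance $\sum_i(k_i+9|A_i|)$ of the reference sheet. Every ground spin is stable, so we may apply \eqref{peierls}, \eqref{rhosum} and Proposition \ref{PS} successively in each hole. A given sequence $(A_i,k_i)_{i\le r}$ thus has probability at most $\prod_iq^{-c(|A_i|+k_i)}$. The sum of $q^{-c(|A|+k)/2}$ over all $(A,k)$ with $x\in\bar A$ is at most $\frac12$. The last claim follows.
\end{proof}

From now on $0<t\le c$, $R=1/t$ and $2L+1\le R$. Every contour in $\gL\times\Z$ is then soft. So at parameter $0$, the skeletons in this cylinder and their weights $W_\gL$ are the same as for $R=\infty$. For one sheet, \eqref{Wsimple} and the argument for \eqref{lip} give
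\begin{equation}\label{transfer}
|\log W_{\gL,t}-\log W_{\gL,0}|\le Ct(E+|D|+|\gL|),\qquad|D|\le(2L+1)E .
\end{equation}
In particular $\delta|D|\le8E$, so dominated convergence as $H\to\infty$ also applies to one sheet at parameter $t$.

By inspecting the heights met by the connected set $X$, we find
\begin{equation}\label{four}
\Phi(X,\zeta^n)+\Phi_0(X)-\Phi(X,\zeta^\uparrow)-\Phi(X,\zeta^\downarrow)=\Phi_0(X)\ind\{X\text{ meets both sheets of }\zeta^n\}.
\end{equation}
Let $\chi_n$ be the sum of the right-hand side, divided by $|\pi X|$, over all $X$ with $0\in\pi X$. Then $|\chi_n|\le q^{-c(n+1)}$. At every site, the pair $(\zeta^n_z,0)$ is a permutation of $(\zeta^\uparrow_z,\zeta^\downarrow_z)$. With \eqref{four}, this gives $\epsilon_n=2\epsilon^\uparrow+n\delta-\chi_n$. By \eqref{phider} we have $\epsilon^\uparrow=\epsilon_*+O(t)$, so
\begin{equation}\label{epsn}
\epsilon_n=2\epsilon_*+n\delta-\chi_n+O(t).
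\end{equation}

\subsection{The upper bound}

Take $L=\lfloor R/4\rfloor$ and $l=\lceil C'(1+\log L/\log q)\rceil$, where $C'$ is a large absolute constant. Let $\mathcal G$ be the set of one-sheet skeletons with $E\le|\gL|$ and with all defects within distance $l$ of the reference sheet. By Lemma \ref{single}, $\mathcal G$ has probability at least $\frac12$ at parameter $0$. On $\mathcal G$ we have $|D|\le Cl|\gL|$. So \eqref{transfer} gives
\[
\log\sum_{\eta\in\mathcal G}W_{\gL,t}(\eta)\ge(\epsilon_*-\tau_0-Ctl)|\gL|-CL .
\]

Let $m=4l$ and take $\eta',\eta''\in\mathcal G$. Place $\eta'$ with its sheet at height $m+1$. Reflect $\eta''$, exchange its colors $1$ and $2$, and place it with its sheet at height $0$. Together they form a skeleton $\eta$ with boundary condition $\zeta^m$, and this map is injective. The local weights factorize. So do the terms $\Phi$, except for sets $X$ which meet both heights $l$ and $3l+1$. These contribute at most $C|\gL|q^{-cl}\le C$. Thus $W_\gL(\eta)\ge cW_\gL(\eta')W_\gL(\eta'')$.

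By Theorem \ref{stab}(i) and \eqref{epsn},
\[
-\tau(t)|\gL|+CL\ge\log\Xi^m_\gL\ge-\big(2\tau_0+m\delta+|\chi_m|+Ctl\big)|\gL|-CL .
\]
Since $\delta$, $|\chi_m|$ and $1/L$ are all at most $Ct$, we obtain $\tau(t)\le2\tau_0+Ctl$.

\subsection{The lower bound}

The inequality $\cZ^n_{L,H}Z^\emptyset(B)\le Z^{T_1}(B)Z^{T_2}(B)$ goes back to \cite{DMMR,Sc}. We need it to be strict by an amount proportional to the area. The gain comes from the fact that the upper cluster is at distance of order $n$ from edges which feel the lower boundary condition.

\begin{lemma}\label{strict}
If $n$ is stable and $2L+1\le R=1/t$, then for $H$ large,
\[
\log\frac{Z^{T_1}(B)\,Z^{T_2}(B)}{\cZ^n_{L,H}\,Z^\emptyset(B)}\ge q^{-C(n+1)}|\gL| .
\]
\end{lemma}

\begin{proof}
By \eqref{dec} and Jensen's inequality, the left-hand side is at least
\[
\mathbf E^n_{L,H}\Big[\log\frac{Z^{T_2}(B)}{Z^\emptyset(B)}-\log\frac{Z^{T_2}(B\setminus\cC_1)}{Z^\emptyset(B\setminus\cC_1)}\Big].
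\]
Given $\cC_1$ and $u\in[0,1]$, give weight $uv$ to the edges which meet $\cC_1$, and weight $v$ to the others. Let $\phi_u^{T_2}$ and $\phi^\emptyset_u$ be the resulting measures on $B$, and put $\Delta_u(\sa)=\phi_u^{T_2}(\sa)-\phi^\emptyset_u(\sa)\ge0$. By \eqref{ratio}, the expression in brackets equals
\[
\int_0^1\sum_{\sa\text{ meeting }\cC_1}\Delta_u(\sa)\,\frac{du}u .
\]

For $x\in\gL$, let $\sa_x$ be the edge from $(x,n+1)$ to $(x,n+2)$. Let $\sa'_x$ be the edge from $(x,-1)$ to $(x,0)$. For $u\ge\frac12$ all weights lie in $[1,q]$. Applying Lemma \ref{harnack} $2(n+2)$ times, and then monotonicity in $u$, we get
\[
\Delta_u(\sa_x)\ge q^{-C(n+1)}\Delta_u(\sa'_x)\ge q^{-C(n+1)}\big(\phi_0^{T_2}(\sa'_x)-\phi_1^\emptyset(\sa'_x)\big).
\]
Now $\phi_0^{T_2}(\sa'_x)$ is the conditional probability under $\bP^n_{L,H}$, given $\cC_1$, that $\sa'_x$ is open and does not meet $\cC_1$. Moreover $\phi_1^\emptyset(\sa'_x)\le q^{-c}$ by \eqref{peierls} and Lemma \ref{bulk}, since every contour in $B$ is soft. The quantity in the lemma is therefore at least
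\[
\tfrac12q^{-C(n+1)}\sum_{x\in\gL}\Big(\bP^n_{L,H}\big((x,n+1)\in\cC_1,\ \xi_{(x,0)}=\zeta^n_{(x,0)}\big)-q^{-c}\Big).
\]
By Proposition \ref{meas}, each term of the sum is at least $\frac12$.
\end{proof}

Let $n$ be stable and take $L=\lfloor t^{-1/2}\rfloor$. We express the four partition functions of Lemma \ref{strict} through \eqref{ES} and \eqref{skel}. For the boundary condition $0$, the only skeleton is the constant one. The local weights of the four reference configurations cancel, and so do the prefactors in \eqref{ES}. By \eqref{four},
\[
\lim_{H\to\infty}\log\frac{\cZ^n_{L,H}\,Z^\emptyset(B)}{Z^{T_1}(B)\,Z^{T_2}(B)}=\log Q^n_\gL-2\log Q^\uparrow_\gL(t)+\chi_n|\gL|+O(L).
\]
Since $t$ is small, we have $CtL\le1$. So \eqref{transfer}, Jensen's inequality and Lemma \ref{single} give
\[
\log Q^\uparrow_\gL(t)\le\log Q^\uparrow_\gL(0)+Ct|\gL|+\log\mathbb E^\uparrow_{\gL,0}\big[e^{CtLE}\big]\le(\epsilon_*-\tau_0+CtL)|\gL|+CL .
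\]
We combine these two displays with Lemma \ref{strict}, \eqref{epsn} and Theorem \ref{stab}(i). The terms $\chi_n$ cancel, and we obtain
\[
-\tau(t)|\gL|-CL\le\log\Xi^n_\gL\le-\big(2\tau_0+n\delta+q^{-C(n+1)}-CtL\big)|\gL|+CL .
\]
Dividing by $|\gL|$ gives $\tau(t)-2\tau_0\ge q^{-C(n+1)}-C\sqrt t$. This completes the proof of Proposition \ref{repel}. \qed

\appendix

\section{Proof of Proposition \ref{PS}}\label{app}

We may assume $\underline e=0$. Then $-1\le f\le0$ and $e_m\le a_m+1$, where $a_m=f_m-f\ge0$. The lower bound follows from \eqref{poly}, \eqref{press} and $K_m\ge\hat K_m$.

We prove the upper bound, for all $m$ at once, by induction on $|V|$. Let $A\subset V^\circ$ be a polymer. The induction hypothesis applies to its holes, so
\[
K_m(A)\le\exp\big(a_m|\bar A|-(\kappa-C)|A|\big).
\]
Call $A$ \emph{wide} if $a_m\wid(A)>1$, and \emph{narrow} otherwise. By \eqref{iso}, $K_m(A)=\hat K_m(A)$ for narrow $A$. When $m$ is stable every polymer is narrow, which will give the last claim of the proposition.

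Decompose $Z_m(V)$ according to the family $\cA$ of supports of the wide external contours, and put $U=V\setminus\bigcup_{A\in\cA}\bar A$. The remaining external contours are narrow, and so is every polymer inside them. By \eqref{press}, the sum over the configurations in $U$ is at most $e^{-f_m|U|+|\partial U|}$. Using \eqref{hyp}, and the induction hypothesis in the holes, we find
\[
Z_m(V)\le e^{-f|V|+|\partial V|}S(V),\qquad S(V):=\sum_\cA e^{-a_m|V\setminus\bigcup_{A\in\cA}\bar A|}\prod_{A\in\cA}e^{-\kappa|A|/2}.
\]
Here $\cA$ ranges over the families of wide polymers whose sets $\bar A$ are disjoint and contained in $V$.

We claim that $S(V)\le1$ for every finite $V$. An estimate of this kind is also the last step of the bound on large contours in \cite{La}. The claim is trivial if $a_m=0$. Otherwise let $k$ be the smallest integer larger than $1/a_m$, so that wide polymers have at least $k$ sites. Let $x$ be the first site of $V$ in lexicographic order. If $x\in\bar A\subset V$, then $x\in A$. So, by induction on $|V|$,
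\[
S(V)\le e^{-a_m}S(V\setminus\{x\})+\sum_{A\ni x\text{ wide}}e^{-\kappa|A|/2}S(V\setminus\bar A)\le e^{-1/k}+4^{-k}\le1 .
\]
This completes the proof. \qed

\end{document}
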